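\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\parskip=\medskipamount
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\KK}{\mathbb K}
\newcommand{\EE}{\mathbb E}
\newcommand{\fg}{\mathfrak g}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\Ztr}{Z^{({\rm tr})}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator*{\Av}{Av}

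\title{Witten's Invariants of Rational Homology Spheres\\
for All Simple Lie Algebras at All Roots of Unity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every simple Lie algebra and every rational homology sphere $M$ containing a colored link, we show that the Witten--Reshetikhin--Turaev invariants at all roots of unity are, up to explicit phases, the values of elements of cyclotomic completions in which only $|H_1(M,\ZZ)|$ is inverted. The order of the root need not be prime, nor coprime to $|H_1(M,\ZZ)|$. The Taylor expansion at $q=1$ is the trivial connection contribution, which therefore converges $p$-adically to the invariants at roots of $p$-power order when $p\nmid|H_1(M,\ZZ)|$. We also prove that the invariants of all closed 3-manifolds with colored links are algebraic integers. Results of this kind at composite orders were known for $sl_2$, and for integral homology spheres.
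\end{abstract}

\section{Introduction}\label{s1}

Witten's invariant of a closed oriented 3-manifold \cite{Wi,RT} is a finite sum of quantum invariants of a surgery link at a root of unity. We recall the formula in the notation of \cite{Le2}.

Let $\fg$ be a simple complex Lie algebra of rank $\ell$ with $N_+$ positive roots, Weyl group $W$, root lattice $Q$, weight lattice $P$ and Weyl vector $\rho$. Short roots have $|\alpha|^2=2$. Let $D$ be the least positive integer with $D(P,P)\subset\ZZ$, and put $q=u^{2D}$. A {\em color} is a strictly dominant weight $\lambda$. It stands for the module $V_\lambda$ of highest weight $\lambda-\rho$. Put
\begin{equation}\label{1.1}
\begin{gathered}
A_\mu(\lambda)=\sum_{w\in W}\sgn(w)\,q^{(w\mu,\lambda)},\qquad
\psi=A_\rho(\rho)=q^{-|\rho|^2}\prod_{\alpha>0}(q^{(\rho,\alpha)}-1),\\
[\lambda]=A_\rho(\lambda)/\psi,\qquad \chi_\mu=A_\mu/A_\rho,\qquad
\theta_\lambda=q^{(|\lambda|^2-|\rho|^2)/2}.
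\end{gathered}
\end{equation}
A framed oriented link $L\subset S^3$ has invariants $J_L(\lambda_1,\dots,\lambda_n)\in\ZZ[u^{\pm1}]$. The unknot gives $[\lambda]$, the positive Hopf link gives $A_\mu(\lambda)/\psi$, and a unit of framing contributes $\theta_\lambda$.

Fix $Y=Q$ (the projective theory) or $Y=P$ (the simply connected theory). For a root of unity $\zeta$, an integer $p$ and $\nu\in P$, define
\begin{equation}\label{1.2}
G_p(\nu;\zeta)=\Av_{\lambda\in\rho+Y}\zeta^{Dp|\lambda|^2+2D(\nu,\lambda)},\qquad
\gamma(\zeta)=G_1(0;\zeta),
\end{equation}
where $\Av$ is the mean of a periodic function. Let $r$ be the order of $\zeta^{2D}$. We call $\zeta$ {\em admissible} if $r>(\rho,\alpha)$ for all roots $\alpha$ and $\gamma(\zeta)\ne0$. These are the usual conditions under which the invariant is defined. Let $\cA$ be the set of colors $\lambda\in\rho+Y$ with $(\lambda,\alpha_0)<r$, where $\alpha_0$ is the highest short root.

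Let $M$ be obtained by surgery on $L$, and let $K\subset M$ be a framed oriented link, possibly empty, with fixed colors in $\rho+Y$. For admissible $\zeta$ put
\begin{equation}\label{1.3}
\Omega(L,K)=\sum_{\lambda_j\in\cA}J_{L\cup K}(\lambda_1,\dots,\lambda_n)\prod_j[\lambda_j]\,\Big|_{u=\zeta},
\qquad
Z(M,K;\zeta)=\frac{\Omega(L,K)}{\Omega_+^{n_+}\Omega_-^{n_-}|\Omega_+|^{n_0}}.
\end{equation}
Here $\Omega_\pm$ is the sum for the $\pm1$-framed unknot, and $n_+,n_-,n_0$ count the positive, negative and zero eigenvalues of the linking matrix of $L$. The number $Z$ is an invariant of the pair $(M,K)$, multiplicative under connected sum (\cite[\S\S2--3]{Le2}, \cite[\S8]{HL}). For $\fg=sl_2$ and $Y=Q$ it is the Kirby--Melvin invariant \cite{KM}, called $Z'$ in \cite{Ro1}.

Now let $M$ be a rational homology sphere (RHS) and put $b=|H_1(M,\ZZ)|$. Suppose first that $M$ is obtained by surgery with coefficients $p_j\ne0$, of signs $\sigma_j$, on a 0-framed algebraically split link (ASL) $L$. Put $u=e^{h/2D}$. The {\em trivial connection contribution} is the series
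\begin{equation}\label{1.4}
\Ztr(M,K)=\prod_{j}\Big((-\sigma_j)^{N_+}q^{(3\sigma_j-p_j)|\rho|^2/2}\Big)\;
\EE_n\cdots\EE_1\Big[J_{L\cup K}(\lambda_1,\dots,\lambda_n)\prod_j q^{(\rho,\lambda_j)}\Big].
\end{equation}
Here $\EE_j$ is the normalized gaussian integral over $\lambda_j$ with weight $e^{hp_j|\lambda_j|^2/2}$, taken term by term in the expansion in $h$. For a general RHS one adds a connected sum $N$ of lens spaces so that $M\#N$ has such a presentation, and divides by $\Ztr(N)$. For $sl_2$, completing the squares turns $b\,\Ztr(M)$ into the surgery formula (1.25) of \cite{Ro1}.

H.~Murakami \cite{Mu} proved that the Kirby--Melvin invariant of a RHS is an algebraic integer at prime $r$, and Ohtsuki \cite{Oh} extracted a power series from these integers. Rozansky identified the series.

\begin{theorem}[L.~Rozansky \cite{Ro1}]\label{t1.1}
Let $\fg=sl_2$ and $Y=Q$, and let $r$ be an odd prime not dividing $b$. Then the coefficients of $(q-1)^n$ in $\left(\frac br\right)Z(M;\zeta)$ and in $\Ztr(M)$ agree modulo $r$ for $n\le(r-1)/2$.
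\end{theorem}

This theorem has since been strengthened in three directions.
\begin{itemize}
\item For $sl_2$, Rozansky \cite{Ro2} proved Lawrence's conjecture that the series converges $r$-adically to the invariant. Habiro \cite{Ha3} showed that for $b=1$ the invariants at all roots of unity are the values of one element of a cyclotomic completion. This was extended to all $b$ by Le \cite{Le3}, Beliakova and Le \cite{BL}, and Beliakova, B\"uhler and Le \cite{BBL,Bu}. Beliakova, Chen and Le \cite{BCL} proved integrality for all 3-manifolds and all roots.
\item For all $\fg$ and prime $r$, Le \cite{Le2} proved integrality and Ohtsuki's congruences in the projective theory.
\item For all $\fg$ and all roots, Habiro and Le \cite{HL} constructed the unified invariant when $b=1$ and $K=\emptyset$.
\end{itemize}
The $sl_2$ results at composite orders rest on Habiro's cyclotomic expansion for ASL. As is pointed out in \cite{BCL}, the lack of such an expansion prevents their extension to higher rank. We remove the restrictions on $\fg$, $b$, $r$ and $K$ simultaneously.

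Every root of unity factors uniquely as $\zeta=\eta\xi$, where the order of $\eta$ divides a power of $b$ and the order of $\xi$ is prime to $b$. The letters $\eta,\xi$ will always denote roots of these two kinds. Put
\begin{equation}\label{1.5}
R=\ZZ[1/b,\eta],\qquad
\cH_{b,\eta}=\varprojlim_{(n,b)=1,\ k\ge1}R[x]/(x^n-1)^k,\qquad u=\eta x .
\end{equation}
An element $I$ of this ring has a value $I(\xi)$ at every $\xi$. It also has an {\em expansion at $\xi$} in $\CC[[h]]$, obtained by setting $x=\xi e^{h/2D}$.

\begin{theorem}\label{t1.2}
Let $\fg$ be any simple Lie algebra, $Y=Q$ or $P$, and let $K$ be a colored link in a RHS $M$ with $|H_1(M,\ZZ)|=b$. For each $\eta$ with $\gamma(\eta)\ne0$ there is a unique $I_\eta(M,K)\in\cH_{b,\eta}$ such that
\begin{equation}\label{1.6}
Z(M,K;\eta\xi)=\epsilon_M(\xi)\,I_\eta(M,K)(\xi)
\end{equation}
whenever $\eta\xi$ is admissible. The factor $\epsilon_M(\xi)$ is a root of unity which depends on $(M,K)$ only through the linking form of $M$. It is the Jacobi symbol $\left(\frac bn\right)^\ell$ if the order $n$ of $\xi$ is odd and prime to the determinant of $D(\cdot,\cdot)$ on $Y$. The expansion of $I_1(M,K)$ at $\xi=1$ is $\Ztr(M,K)$.
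\end{theorem}

Since $\gamma(\eta\xi)=\gamma(\eta)\gamma(\xi)$, the theorem covers every admissible root. It implies the analog of Lawrence's conjecture for all $\fg$ and all prime powers.

\begin{corollary}\label{c1.1}
The series $\Ztr(M,K)$ and the linking form determine $Z(M,K;\zeta)$ for all admissible $\zeta$ of order prime to $b$. If $Y=Q$, then
\begin{equation}\label{1.7}
q^{(b-1)|\rho|^2/2}\,\Ztr(M,K)\in\ZZ[1/b][[q-1]].
\end{equation}
If moreover the order of an admissible $\zeta$ is a power of a prime $l\nmid b$, then the series \eqref{1.7} converges $l$-adically at $q=\zeta^{2D}$ to $\zeta^{D(b-1)|\rho|^2}\epsilon_M(\zeta)^{-1}Z(M,K;\zeta)$.
\end{corollary}

Theorem \ref{t1.2} says nothing about the primes dividing $b$, or about manifolds with infinite homology. A separate argument gives integrality in these cases too.

\begin{theorem}\label{t1.3}
For every $\fg$, $Y$ and admissible $\zeta$, and every colored link $K$ in a closed connected oriented 3-manifold $M$, the invariant $Z(M,K;\zeta)$ is an algebraic integer.
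\end{theorem}

The proofs do not use the main theorems of the papers quoted above, but they borrow several ideas from them. In Section \ref{s2} we estimate tangle invariants near one root of unity. The main estimate, Proposition \ref{p2.2}, is an analog for all $\fg$ and all roots of the bound $m_j\le n-m$ used in \cite{Ro1}. Our ``bounded'' functionals are a local, coordinate-free version of the core subalgebra and twist forms of \cite{HL}, and the use of Seifert surfaces follows \cite{Ha2,HL}. In Section \ref{s3} we assemble the local estimates by Newton interpolation in the color, a tool applied to type $A$ knot invariants in \cite{Ha3,BG,FZ}, and by the Laplace transform method of \cite{BBlL}. In Section \ref{s4} we pass to a general RHS by inserting colored knots into lens spaces, as in \cite{BBL}. In Section \ref{s5} we prove Theorem \ref{t1.3}. Section \ref{s6} comments on the scope of the results.

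\section{Divisibility of Tangle Invariants near a Root of Unity}\label{s2}

In this section $\zeta$ is any root of unity, admissible or not, and colors are arbitrary. We put
\[
u=\zeta e^{h/2D},\qquad \cO=\CC[[h]],\qquad \KK=\CC((h)),
\]
and write $\val$ for the order in $h$.

Let $U$ be Lusztig's divided power form of the quantum group, with scalars extended to $\cO$. By a {\em module of class $c\in P/Q$} we mean a $U$-module of type 1, free of finite rank over $\cO$, whose weights lie in $c$. Examples are the Weyl modules $V_\lambda$. Modules are closed under duals and tensor products, they become semisimple over $\KK$, and the operators of colored tangles are defined over $\cO$. The $R$-matrix is the product of the diagonal operator $q^{({\rm wt},{\rm wt})/2}$ and a sum
\begin{equation}\label{2.1}
\sum_{\bf n}c_{\bf n}E^{({\bf n})}\otimes F^{({\bf n})},\qquad
c_{\bf n}=\text{unit}\cdot\prod_{\alpha>0}\prod_{j=1}^{n_\alpha}(1-q^{j|\alpha|^2/2}),
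\end{equation}
over the divided power PBW monomials (see \cite{Lu,Le1,HL}).

Let $\cC=\bigoplus_c\cC_c$ be the $\cO$-module spanned by the matrix coefficients of all modules. It is the sum of the images of the $V^*\otimes V$ in $\cC\otimes\KK=\bigoplus_\lambda V_\lambda^*\otimes V_\lambda\otimes\KK$, and $U$ acts on it. We use the standard calculus of bottom tangles \cite{Ly,Ha2}. A {\em bottom arc} is a framed oriented arc in a cube with two adjacent endpoints on the bottom face. A tangle $T$ made of $n$ bottom arcs and some closed colored components defines a $U$-invariant functional $J_T:\cC^{\otimes n}\to\cO$. Substituting the quantum trace $\tr_\lambda\in\cC$ closes an arc and colors it by $\lambda$.

More generally, a tangle in a cube with $m$ one-handles on its top defines a map $\cC^{\otimes n}\to\cC^{\otimes m}$, which is invariant under isotopy in the handlebody. One cuts each handle and applies $X^*\otimes X\to\cC$, where $X$ is the tensor product of the strands in that handle. We also allow further colored strands with endpoints on the top face.

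A small bottom arc labelled by $\phi\in\cC$ which encircles a strand $X$ acts on it by
\begin{equation}\label{2.2}
\Theta_X(\phi)=(\phi\otimes{\rm id})(R_{21}R)\in\End(X).
\end{equation}
Applying $\Theta_X$ to the factor of a handle thus has a geometric meaning: attach a 2-handle along the longitude of that handle, and color its cocore by $X$.

Let $\omega:\cC\otimes\cC\to\cO$ be the invariant of the clasp whose closure is the positive Hopf link. We can bend the ends of $X$ down on either side of the small arc. Hence the matrix entries of the $\Theta_X$, for $X$ of class $c$, span the module of functionals $\omega(\cdot,\cC_c)$, and this module equals $\omega(\cC_c,\cdot)$. Define
\begin{equation}\label{2.3}
\cF^c_k=\{\phi\in\cC:\ \omega(\phi,\cC_c)\subset h^k\cO\},\qquad
\cF_k=\bigcap_c\cF_k^c,\qquad \cF_\infty=\bigcap_k\cF_k .
\end{equation}
Modulo $h^k$ the sum \eqref{2.1} is finite, and $q^{(\mu,\nu)/2}=\zeta^{D(\mu,\nu)}e^{h(\mu,\nu)/2}$ is a finite sum of products of a function of $\mu$ and a function of $\nu$. So $\omega$ has finite rank modulo $h^k$, and
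\begin{equation}\label{2.4}
\cC/\cF_k\ \text{ is a finitely generated $\cO$-module.}
\end{equation}

\begin{lemma}\label{l2.1}
Consider a tangle in a cube with handles. Suppose that some of its bottom arcs, completed by segments in the bottom face, bound disjoint discs which induce their framings. If these arcs are labelled by $\phi_i\in\cF_{k_i}$, then the value of the tangle is divisible by $h^{\sum k_i}$. If the strands piercing the $i$-th disc have total class $c$, then $\phi_i\in\cF^c_{k_i}$ suffices.
\end{lemma}

Indeed, shrink the discs towards the bottom, dragging the piercing strands along. The value of the tangle then factors through $\bigotimes_i\Theta_{X_i}(\phi_i)$, where $X_i$ is the tensor product of the strands through the $i$-th disc. This proves the lemma.

\begin{lemma}\label{l2.2}
Every $y\in\cC^{\otimes m}$ is a finite sum of terms $a\,e_1\otimes\dots\otimes e_m$, with $a\in\cO$, $e_j\in\cF_{d_j}$ and $0\le d_j\le\infty$, having the following property. Let $S\subset\{1,\dots,m\}$, and suppose that $y$ becomes divisible by $h^k$ whenever maps $\Theta_{X_j}$ are applied to all the factors $j\in S$. Then every term satisfies
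\begin{equation}\label{2.5}
\val a+\sum_{j\in S}d_j\ge k .
\end{equation}
If the $j$-th factor of $y$ lies in $\cC_0$, we may take $e_j\in\cC_0$.
\end{lemma}

To prove the lemma, choose finite-dimensional subspaces of $\cC\otimes\KK$ whose intersections $E_j$ with $\cC$ satisfy $y\in E_1\otimes\dots\otimes E_m$. Take $E_j\subset\cC_0$ when possible. Each $E_j$ is free of finite rank, because finitely many evaluations on $U$ embed it in a free $\cO$-module. The quotient $\cC/E_j$ is torsion-free.

Put the submodule $\omega(\cdot,\cC)|_{E_j}$ of the dual of $E_j$ in Smith normal form. We obtain a basis $e^i$ of $E_j$ and functionals $\delta^i\in\omega(\cdot,\cC)$ such that $e^i\in\cF_{d^i}$, $\delta^i(e^i)=h^{d^i}$, and $\delta^i(e^{i'})=0$ for $i'\ne i$. Here $h^\infty=0$. Expand $y$ in these bases and apply the $\delta^i$ to the factors in $S$. The result is divisible by $h^k$ in the product of the remaining $E_j$, since the quotients are torsion-free. Its coefficients give \eqref{2.5}. This proves the lemma.

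We call a functional $J$ on $\cC^{\otimes n}$ {\em bounded} if
\begin{equation}\label{2.6}
\val J(\phi_1,\dots,\phi_n)\ge\tfrac12(k_1+\dots+k_n)\qquad\text{for all }k_i\ge0,\ \phi_i\in\cF_{k_i}.
\end{equation}

\begin{proposition}\label{p2.1}
Let $T$ be a tangle in the cube made of bottom arcs and closed colored components. Then $J_T$ satisfies \eqref{2.6}, provided that $\phi_i\in\cC_0$ for every arc of odd framing.
\end{proposition}

We first prove this when all arcs have even framing. A closed component can be opened to an arc labelled by $\tr_\lambda\in\cF_0$, and a change of its framing only contributes a unit. So we may assume that there are no closed components.

Crossing changes turn $T$ into the trivial 0-framed bottom tangle $T_0$, since they can also change a framing by $\pm2$. Thus $T$ and $T_0$ agree outside $m$ disjoint balls, in each of which $T$ is a clasp and $T_0$ is a pair of unclasped arcs. Pull the balls to the top of the cube. The part of the tangle below them is a tangle in a cube with $2m$ handles. Let $y\in\cC^{\otimes2m}$ be its value on $\phi_1\otimes\dots\otimes\phi_n$. Then $J_T(\phi_1,\dots,\phi_n)$ is obtained by applying the $m$ clasps to $y$.

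If we apply maps $\Theta_{X_j}$ to all the factors of $y$ instead, we get $T_0$ with some extra strands. By Lemma \ref{l2.1} the result is divisible by $h^{\sum k_i}$. So \eqref{2.5} holds with $S=\{1,\dots,2m\}$ and $k=\sum k_i$. Each arc of a clasp bounds a disc, so the value of a clasp on $\cF_d\otimes\cF_{d'}$ has order at least $\max(d,d')\ge(d+d')/2$. Each term of $y$ therefore contributes order at least $\val a+\frac12\sum d_j\ge k/2$. This proves the even case.

For odd framings, and later for surgery, we need a supply of bounded functionals. Put
\[
P_0=\{\beta\in P:\ \zeta^{2D(\beta,\nu)}=1\text{ for all }\nu\in P\}.
\]
Let $\alpha=\sum a_i\alpha_i\in Q$, and let $\varpi_i$ be the fundamental weights and $a_{ij}$ the Cartan integers. Then $|\alpha|^2/2=\sum_i(\alpha,\varpi_i)\big(a_i+\sum_{j>i}a_{ij}a_j\big)$. It follows that
\begin{equation}\label{2.7}
\text{the function }\mu\mapsto\zeta^{D|\mu|^2}\text{ on $P$ is periodic under }Q\cap P_0 .
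\end{equation}

Let $\cM$ be the ring of functions $P\to\cO$ which are uniform $h$-adic limits of finite sums $\sum a_\nu q^{(\nu,\lambda)}$ with $a_\nu\in\cO$ and $\nu\in P$. Define $\cM_c$ in the same way with $\nu\in c$. Modulo any power of $h$ these functions are quasi-polynomials in $\lambda$. Hence a congruence between them which holds on a translate of the dominant cone holds on all of $P$.

\begin{lemma}\label{l2.3}
Let $s\in\CC$, $\nu\in P\otimes\CC$ and $c\in P/Q$. Let $a:\rho+c\to\CC$ be periodic under $Q\cap P_0$. Then there is a bounded invariant functional $t:\cC\to\cO$ such that for all colors $\mu\in\rho+c$
\begin{equation}\label{2.8}
t(\tr_\mu)=\psi^{-1}e^{sh|\mu|^2/2}\sum_{w\in W}\sgn(w)\,a(w\mu)\,e^{h(\nu,w\mu)} .
\end{equation}
\end{lemma}

An invariant functional $\cC\to\KK$ is determined by its values on the $\tr_\mu$, and these values are arbitrary. For $f\in\cM$ define one by
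\[
t_{s,f}(\tr_\mu)=\psi^{-1}e^{sh|\mu|^2/2}\sum_w\sgn(w)f(w\mu).
\]
We claim that it is bounded. Let $n$ be the order of $\zeta$. Suppose first that $f(\mu)=q^{(\beta,\mu)}$ with $\beta\in P$, and that $s\in2n\ZZ$. If $\beta$ lies on a wall, then $t_{s,f}=0$. Otherwise $t_{s,f}$ is a unit times the invariant of an $s$-framed trivial arc with a meridian colored by the dominant conjugate of $\beta$. It is bounded by the even case above.

For fixed $\phi$, each coefficient of the Laurent series $t_{s,f}(\phi)$ is a polynomial in $s$. So the bound holds for all $s\in\CC$. It passes to $\cO$-linear combinations and to limits of $f$, which proves the claim.

It remains to extend $a(\mu)e^{h(\nu,\mu)}$ to an element of $\cM$. The functions $q^{(n\varpi_i,\mu)}=e^{hn(\varpi_i,\mu)}$ are $1$ modulo $h$, so their complex powers lie in $\cM$ by the binomial series. Thus $e^{h(\nu,\mu)}\in\cM$ for every $\nu$. Consequently $\cM$ contains the characters $\zeta^{2D(\beta,\mu)}$, $\beta\in P$, and hence all complex functions on $P/P_0$. The function $a$ is the restriction of one of these. This proves the lemma.

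Take $c=0$, $s=1$, $\nu=\rho$ and $a(\mu)=\zeta^{D|\mu|^2+2D(\rho,\mu)}$, which is allowed by \eqref{2.7}. The lemma shows that the invariant of a trivial arc with one positive kink satisfies \eqref{2.6} on $\cC_0$. Now repeat the proof of the even case, adding for each arc of odd framing a ball in which $T$ has a kink and $T_0$ has none. The corresponding factor of $y$ lies in $\cC_0$, so the same estimate applies. This completes the proof of Proposition \ref{p2.1}.

\begin{proposition}\label{p2.2}
Let $T$ consist of 0-framed bottom arcs $T_1,\dots,T_n$ with pairwise linking numbers zero, and of a link $K$ with colors $\mu_j$. Let $c_i\in P/Q$ be the class of $\sum_j{\rm lk}(T_i,K_j)(\mu_j-\rho)$. Then for each $i$
\begin{equation}\label{2.9}
\val J_T(\phi_1,\dots,\phi_n)\ge k_i+\frac12\sum_{j\ne i}k_j
\qquad\text{if }\phi_i\in\cF^{c_i}_{k_i}\text{ and }\phi_j\in\cF_{k_j}\ (j\ne i).
\end{equation}
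\end{proposition}

To prove the proposition, choose a connected Seifert surface $\Sigma$ for $T_i$ (completed by a bottom segment) which misses the other arcs. This is possible because the linking numbers vanish. We may assume that every component of $K$ meets $\Sigma$, transversally. Present $\Sigma$ as a disc with $2g$ bands which miss $K$. Choose the bands so that their cores close up to a standard system of curves $a_1,b_1,\dots,a_g,b_g$.

Let $H$ be the union of $\Sigma\times[0,1]$ and a neighborhood of $K$. It is a ball with one handle for each band and one for each arc of $K\setminus\Sigma$. The curves $a_j\times0$ and $b_j\times1$ on $\partial H$ are disjoint. Each runs once over its own band and over no other handle. Complete them to a system of disjoint longitudes of all the handles, choosing the new ones to have even framing in the cube. This identifies $H$ with a standard cube with handles.

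Let $y$ be the value on $\phi_i$ of the tangle $T_i\cup K\subset H$. Let $T'$ be the bottom tangle formed by the cores of the handles and the other arcs $T_j$. Then
\begin{equation}\label{2.10}
J_T(\phi_1,\dots,\phi_n)=J_{T'}(\phi_1,\dots,\phi_{i-1},y,\phi_{i+1},\dots,\phi_n).
\end{equation}
A band carries two oppositely oriented strands of $T_i$, so its factor of $y$ lies in $\cC_0$.

Apply maps $\Theta_{X_j}$ to the factors of the $a$-bands, that is, attach 2-handles along the curves $a_j\times0$. The surface $\Sigma\times0$ now compresses to a disc, so $T_i$ bounds a disc inducing its framing. This disc is pierced by $K$ with total class $c_i$, and by each cocore twice, with opposite signs. By Lemma \ref{l2.1} the result is divisible by $h^{k_i}$. The same holds for the $b$-bands, with $\Sigma\times1$ in place of $\Sigma\times0$.

We thus have two inequalities \eqref{2.5}. Their average says that every term of $y$ satisfies
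\[
\val a+\frac12\sum_{\rm bands}d_j\ge k_i .
\]
Applying Proposition \ref{p2.1} to $T'$ in \eqref{2.10} gives \eqref{2.9}. This proves the proposition.

We next define the local surgery operation. Call a functional $\Psi:\cC\to\cO$ {\em tame} if $\Psi(\cF_k)\subset h^k\cO$ for all $k$, and {\em $c$-tame} if $\Psi(\cF^c_k)\subset h^k\cO$ for all $k$. A $c$-tame functional is tame.

\begin{lemma}\label{l2.4}
Let $\Psi$ be tame, and let $t$ be a bounded invariant functional on $\cC$.

{\rm(a)} For each $k$ there is $\phi^{(k)}\in\cC$, unique modulo $\cF_k$, with $\Psi\equiv\omega(\cdot,\phi^{(k)})$ modulo $h^k$. If $\Psi$ is $c$-tame, we may take $\phi^{(k)}\in\cC_c$.

{\rm(b)} The limit $\langle t,\Psi\rangle=\lim_k t(\phi^{(k)})$ exists and is a $U$-invariant linear function of $\Psi$.

{\rm(c)} If $\val\Psi(\phi)\ge m+d/2$ for all $d$ and all $\phi\in\cF_d$, then $\val\langle t,\Psi\rangle\ge m$.
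\end{lemma}

By \eqref{2.4} there is a finitely generated $E$ with $E+\cF_k=\cC$. The Smith normal form gives two bases $e_i$ and $e_i'$ of $E$ with $\omega(e_i,e'_j)=h^{d_i}\delta_{ij}$. Both $e_i$ and $e_i'$ lie in $\cF_{\min(d_i,k)}$. So
\begin{equation}\label{2.11}
\phi^{(k)}=\sum_{d_i<k}h^{-d_i}\,\Psi(e_i)\,e_i'
\end{equation}
lies in $\cC$. The required congruence holds on every $e_i$ and on $\cF_k$, hence on $\cC$. Uniqueness follows from \eqref{2.3} and $\omega(\cdot,\cC)=\omega(\cC,\cdot)$. In the $c$-tame case use instead the rectangular matrix of $\omega$ on $E\times E'$, where $E'\subset\cC_c$ is finitely generated and $E'+\cF_k\supset\cC_c$. Then $e_i\in\cF^c_{\min(d_i,k)}$, and the same formula works. This proves (a).

Since $t(\cF_k)$ has order at least $k/2$, the limit in (b) exists and is independent of choices. Composing $\Psi$ with the action of an element of $U$ acts on $\phi^{(k)}$ by the antipode of that element, because $\omega$ is invariant. Invariance of $t$ now gives (b). Finally, under the hypothesis of (c), each term $h^{-d_i}\Psi(e_i)t(e_i')$ has order at least $-d_i+(m+d_i/2)+d_i/2=m$. This proves the lemma.

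An invariant functional $\Psi$ restricts on $V_\lambda^*\otimes V_\lambda$ to a multiple $f(\lambda)$ of the evaluation. We call $f$ its {\em symbol}. Thus $\Psi(\tr_\lambda)=[\lambda]f(\lambda)$, and the symbol of $\omega(\cdot,\tr_\mu)$ is $\chi_\mu$.

\begin{lemma}\label{l2.5}
Let $\Psi$ be invariant and $c$-tame, with symbol $f$.

{\rm(a)} The symbol extends to a $W$-invariant function in $\cM_c$.

{\rm(b)} Suppose that finite sums $\sum_\mu a_{N,\mu}\chi_\mu$, with $a_{N,\mu}\in\cO$, converge to $f$ at every color as $N\to\infty$. Then they converge uniformly, and $\sum_\mu a_{N,\mu}t(\tr_\mu)\to\langle t,\Psi\rangle$ for every bounded invariant $t$.
\end{lemma}

Let $\phi_\lambda$ be the matrix coefficient of the highest weight vector of $V_\lambda$ and its dual vector. Only the terms with ${\bf n}=0$ in \eqref{2.1} contribute to $\Theta_X(\phi_\lambda)$, so this operator is $q^{(\lambda-\rho,{\rm wt})}$. Take $\phi^{(k)}\in\cC_c$ as in Lemma \ref{l2.4}. Then $f(\lambda)=\Psi(\phi_\lambda)\equiv\omega(\phi_\lambda,\phi^{(k)})$ modulo $h^k$, and the last expression is a finite sum $\sum_{\nu\in c}a_\nu q^{(\nu,\lambda)}$ with $a_\nu\in\cO$. So $f$ extends to an element of $\cM_c$.

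The symmetry follows from Harish-Chandra's argument. By \eqref{2.1}, the functional $\omega(\cdot,\phi^{(k)})$ is evaluation at an element $z$ of the quantum group with Cartan part indexed by $P$. This element acts on $V_\lambda$ as the scalar $f(\lambda)$ modulo $h^k$. For $\lambda\in P$, let $v$ generate the Verma module of highest weight $\lambda-\rho$. Fix a simple root $\alpha_i$, and let $z_n(\lambda)$ be the diagonal entry of $z$ at $F_i^nv$, which spans its weight space. Modulo $h^k$ this entry is a quasi-polynomial in $\lambda$. Deep in the dominant cone $z_n\equiv z_0\equiv f$, so these congruences hold on $P$. If $(\lambda,\alpha_i^\vee)=n\ge1$, then $F_i^nv$ is a singular vector, so $z_n(\lambda)=z_0(s_i\lambda)$. Hence $f(s_i\lambda)\equiv f(\lambda)$ modulo every $h^k$. This proves (a).

For (b), put $\Psi_N=\omega(\cdot,\sum_\mu a_{N,\mu}\tr_\mu)$. These functionals are tame. They converge to $\Psi$ at each element of $\cC$, since an element involves only finitely many $V_\lambda$. By \eqref{2.4}, for every $k$ we have $\Psi_N\equiv\Psi$ modulo $h^k$ on all of $\cC$ when $N$ is large. Both assertions follow. This proves the lemma.

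\section{Gaussian Sums and Surgery on Algebraically Split Links}\label{s3}

In this section $b$ is any positive integer divisible by the prime factors of the surgery coefficients. We fix $\eta$ with $\gamma(\eta)\ne0$ and write $\cH=\cH_{b,\eta}$.

Let $p$ divide a power of $b$. By Hensel's lemma, $x$ has a unique $p$-th root $x^{1/p}\in\cH$ whose value at each $\xi$ is $\xi^{p^*}$. Here $p^*$ is the inverse of $p$ modulo the order of $\xi$.

\begin{lemma}\label{l3.1}
{\rm(a)} An element of $\cH$ is determined by its expansions. A sequence converges in $\cH$ if its expansions converge $h$-adically at every $\xi$.

{\rm(b)} For $j\ne0$, the elements $1-u^j$ and $1-(\eta x^{1/|p|})^j$ differ by a unit factor.

{\rm(c)} If all the expansions of $y\in\cH$ are divisible by those of $1-u^j$, where $j\ne0$, then $y\in(1-u^j)\cH$.

{\rm(d)} An element of $\cH$ is determined by its expansion at $1$. It is also determined by its values at the roots $\xi$ of all sufficiently large prime orders.
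\end{lemma}

Part (a) holds because $R[x]/(x^n-1)^k$ embeds in the product of the rings $\CC[h]/h^k$ over the $n$-th roots of unity.

Let $\eta'\ne1$ be a root of unity whose order divides a power of $b$, and let $x'$ be a power of some $x^{1/p}$. Modulo $x^n-1$, the element $1-\eta'x'$ divides $1-\eta'^{\,n}$, which is a unit. So $1-\eta'x'$ is a unit of $\cH[\eta']$. This proves (b) and (c) when $\eta^j\ne1$. It also shows that $(1-x'^{\,m})/(1-x')$ is a unit when $m$ divides a power of $b$. This gives (b) when $\eta^j=1$, and reduces (c) to division by $x^j-1$ with $j>0$ prime to $b$. In that case write $y$ as a limit of polynomials. They eventually vanish at the $j$-th roots of unity, so they are divisible by $x^j-1$ in $R[x]$. The quotients converge by (a).

For $\eta=1$, part (d) is a case of Habiro's injectivity theorems \cite[Theorems 4.1 and 6.1]{Ha1}; see also \cite[\S3]{BBL}. In general, expand in a $\ZZ$-basis of $\ZZ[\eta]$, which stays linearly independent over every $\QQ(\xi)$. This proves the lemma.

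We need some elementary properties of the sums \eqref{1.2}. The Chinese remainder theorem and the shift $\lambda\mapsto\lambda-p^*\nu$ give
\begin{equation}\label{3.1}
G_p(\nu;\eta\xi)=G_p(\nu;\eta)\,G_p(\nu;\xi),\qquad
G_p(\nu;\xi)=\gamma(\xi^p)\,\xi^{-p^*D|\nu|^2}\quad(\nu\in Y).
\end{equation}
For $p=\pm1$ the second formula holds at any root of unity.

Let $Y_0=\{\beta\in Y:\zeta^{2D(\beta,Y)}=1\}$. Translation by $\beta\in Y_0$ multiplies the function $\zeta^{D|\lambda|^2}$ on $\rho+Y$ by a constant sign. As for any quadratic Gauss sum, $\gamma(\zeta)\ne0$ exactly when all these signs are $+1$, and then $\gamma(\zeta)$ is a root of unity times $|Y/Y_0|^{-1/2}$. In particular $\gamma(\eta^{\pm1})$ are units of $R$. Also $\gamma(\xi)\ne0$ if $\xi$ has odd order, so $\eta\xi$ is admissible when $\xi$ has large prime order. For $\gamma(\xi)\ne0$ put
\begin{equation}\label{3.2}
\epsilon_p(\xi)=\gamma(\xi^p)/\gamma(\xi^\sigma),\qquad\sigma=\sgn p .
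\end{equation}
This is a root of unity. If the order $n$ of $\xi$ is odd and prime to the determinant of $D(\cdot,\cdot)$ on $Y$, then $\gamma(\xi)$ is the Gauss sum of a nondegenerate quadratic form of rank $\ell$ over $\ZZ/n$. In that case $\epsilon_p(\xi)=\big(\frac{|p|}n\big)^\ell$.

For a color $\mu\in\rho+Y$ define
\begin{equation}\label{3.3}
t_p(\mu)=\frac{(-\sigma)^{N_+}q^{(3\sigma-p)|\rho|^2/2}}{\psi\,\gamma(\eta^\sigma)}
\sum_{w\in W}\sgn(w)\,G_p(\rho+w\mu;\eta)\,x^{-D|\rho+w\mu|^2/p}.
\end{equation}

\begin{lemma}\label{l3.2}
For every $\xi$ and every class $c\subset Y$ there is a bounded invariant functional at $\zeta=\eta\xi$ whose value on $\tr_\mu$, for $\mu\in\rho+c$, is the expansion of $t_p(\mu)$ at $\xi$. Moreover $t_p(\mu)\in\cH$. If $\zeta$ is admissible, then
\begin{equation}\label{3.4}
\frac1{\Omega_\sigma}\sum_{\lambda\in\cA}\theta_\lambda^p\,[\lambda]^2\chi_\mu(\lambda)\Big|_{u=\zeta}
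=\epsilon_p(\xi)\,t_p(\mu)(\xi).
\end{equation}
\end{lemma}

Up to a unit independent of $\mu$, the expansion of \eqref{3.3} has the form \eqref{2.8} with
\[
s=-1/p,\qquad\nu=-\rho/p,\qquad a(\mu)=G_p(\rho+\mu;\eta)\,\xi^{-p^*D|\rho+\mu|^2}.
\]
Both $\eta$ and $\xi$ are powers of $\zeta$, so $a$ is periodic under $Q\cap P_0$ by \eqref{2.7}. Lemma \ref{l2.3} provides the functional. In particular the expansions of $t_p(\mu)$ have no poles, so $t_p(\mu)\in\cH$ by Lemma \ref{l3.1}(c).

At $u=\zeta$ the summand of \eqref{3.4} is invariant under $W\ltimes rQ$ and vanishes on the walls of the fundamental alcove of this group. So the sum equals
\[
|Y/rQ|\;\psi^{-2}q^{-p|\rho|^2/2}\sum_w\sgn(w)\,G_p(\rho+w\mu;\zeta).
\]
For $p=\sigma$ and $\mu=\rho$, eq.~\eqref{3.1} turns this into
\begin{equation}\label{3.5}
\Omega_\sigma=|Y/rQ|\;\psi^{-1}(-\sigma)^{N_+}q^{-3\sigma|\rho|^2/2}\,\gamma(\zeta^\sigma).
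\end{equation}
Dividing, and using \eqref{3.1} with $\nu=\rho+w\mu\in Y$, we get \eqref{3.4}. This proves the lemma.

\begin{proposition}\label{p3.1}
Let $(M,K)$ be obtained by surgery with coefficients $p_1,\dots,p_n\ne0$ on a 0-framed ASL $L$. Then there is $I\in\cH$ such that
\[
Z(M,K;\eta\xi)=I(\xi)\prod_j\epsilon_{p_j}(\xi)
\]
whenever $\eta\xi$ is admissible. If $\eta=1$, the integrals in \eqref{1.4} are well defined, and \eqref{1.4} is the expansion of $I$ at $1$.
\end{proposition}

To prove the proposition, open the components of $L$ into bottom arcs, keeping $K$ closed. We get a tangle $T$ as in Proposition \ref{p2.2}, with classes $c_i\subset Y$.

{\em Local surgery.} Fix $\xi$, and let $t^{(i)}$ be the functional of Lemma \ref{l3.2} for $p_i$ and $c_i$. Starting from $J^{(0)}=J_T$, define
\begin{equation}\label{3.6}
J^{(i)}(\phi_{i+1},\dots,\phi_n)=\big\langle t^{(i)},\,J^{(i-1)}(\,\cdot\,,\phi_{i+1},\dots,\phi_n)\big\rangle .
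\end{equation}
By induction, $J^{(i)}$ is well defined, is invariant, and satisfies \eqref{2.9} in its remaining arguments. Indeed, inequality \eqref{2.9} for $J^{(i-1)}$ and the index $i$ says that the functional in the bracket is $c_i$-tame. The inequalities for the indices $j>i$ pass to $J^{(i)}$ by Lemma \ref{l2.4}(c), and invariance passes by Lemma \ref{l2.4}(b).

{\em Global surgery.} For all colors $\lambda_{i+1},\dots,\lambda_n\in P$ we construct an element $J_i(\lambda_{i+1},\dots,\lambda_n)\in\cH$ whose expansion at every $\xi$ is $J^{(i)}(\tr_{\lambda_{i+1}},\dots,\tr_{\lambda_n})$. We begin with $J_0=J_{L\cup K}$. Suppose that $J_{i-1}$ has been constructed. Fix $\lambda_{i+1},\dots,\lambda_n$ and put
\begin{equation}\label{3.7}
f(\lambda)=J_{i-1}(\lambda,\lambda_{i+1},\dots,\lambda_n)/[\lambda].
\end{equation}
At each $\xi$ this is the symbol of an invariant $c_i$-tame functional. By Lemma \ref{l2.5}(a), its expansion is a $W$-invariant element of $\cM_{c_i}$. In particular $f(\lambda)\in\cH$, by Lemma \ref{l3.1}(c) and the product formula for $[\lambda]$.

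Choose $\nu\in c_i$. Put $z_j=q^{(\alpha_j,\lambda)}$ and $q_j=q^{|\alpha_j|^2/2}$. Let $f_N$ be the function which agrees with $f$ on the box $1\le(\lambda,\alpha_j^\vee)\le N$ and equals $q^{(\nu,\lambda)}$ times a polynomial of degree less than $N$ in each $z_j$. Its coefficients are combinations of finitely many values of $f$, with denominators that are products of binomials $1-q^m$.

Consider this interpolation at a given $\xi$, first for $q^{(\nu,\lambda)}$ times a Laurent polynomial in the $z_j$ over $\cO$. It amounts to taking the remainder modulo the polynomials $\prod_{m=1}^N(z_j-q_j^m)$, which are monic with unit constant term. So the interpolant has coefficients in $\cO$. At every $\lambda\in P$ its error lies in the ideal generated by the products $\prod_{m=1}^N(1-q_j^m)$, because $q$-binomial coefficients are Laurent polynomials. For fixed $N$ both properties pass to uniform limits, hence to $f$. By Lemma \ref{l3.1}(c), the coefficients of $f_N$ lie in $\cH$. Also $f_N\to f$ on all of $P$, at every $\xi$.

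By Weyl's character formula we can write
\begin{equation}\label{3.8}
\frac1{A_\rho(\lambda)}\sum_{w}\sgn(w)\,q^{(\rho,w\lambda)}f_N(w\lambda)
=\sum_{\mu\in\rho+c_i}a_{N,\mu}\,\chi_\mu(\lambda),\qquad a_{N,\mu}\in\cH .
\end{equation}
Since $f$ is $W$-invariant, these finite sums converge to $f$ at every color and every $\xi$. By Lemma \ref{l2.5}(b) and Lemma \ref{l3.1}(a), the limit
\begin{equation}\label{3.9}
J_i(\lambda_{i+1},\dots,\lambda_n)=\lim_{N\to\infty}\sum_\mu a_{N,\mu}\,t_{p_i}(\mu)
\end{equation}
exists in $\cH$ and has the required expansions. We put $I=J_n$.

{\em Values at admissible roots.} Let $\eta\xi$ be admissible. For large $N$, the sum \eqref{3.8} and $f$ take the same value at $x=\xi$ for every $\lambda$ in the finite set $\cA$. So \eqref{3.4} and \eqref{3.9} give, at $x=\xi$,
\[
\epsilon_{p_i}(\xi)\,J_i(\lambda_{i+1},\dots)=\frac1{\Omega_{\sigma_i}}\sum_{\lambda\in\cA}
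\theta_\lambda^{p_i}\,[\lambda]\,J_{i-1}(\lambda,\lambda_{i+1},\dots).
\]
Combining these equations for $i=1,\dots,n$, we obtain the surgery formula \eqref{1.3}.

{\em Expansion at $1$.} Let $\eta=\xi=1$. In an element of $\cM$, the coefficient of $h^m$ is a polynomial in $\lambda$ of degree at most $m$. That term has a gaussian integral of order at least $m/2$. So $\EE_i$ is defined and continuous on $\cM$, and $\EE_i\,q^{(\beta,\lambda)}=q^{-|\beta|^2/2p_i}$. Thus \eqref{3.3} reads
\[
t_{p_i}(\mu)=(-\sigma_i)^{N_+}q^{(3\sigma_i-p_i)|\rho|^2/2}\;\EE_i\big[q^{(\rho,\lambda)}[\lambda]\,\chi_\mu(\lambda)\big].
\]
The sums \eqref{3.8} converge uniformly by Lemma \ref{l2.5}(b). Hence the same formula, with $f$ in place of $\chi_\mu$, gives $J_i$. Iterating it yields \eqref{1.4}. This proves the proposition.

For Corollary \ref{c1.1} we record which powers of $u$ occur when $Y=Q$ and $\eta=1$. Let $\cH^q\subset\cH$ be the closure of $\ZZ[1/b][q]$. It is the ring \eqref{1.5} in the variable $q$, so Lemma \ref{l3.1} applies to it. We claim that
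\begin{equation}\label{3.10}
J_i(\lambda_{i+1},\dots,\lambda_n)\prod_{j>i}[\lambda_j]\ \in\ q^{\sum_{j\le i}(\sigma_j-p_j)|\rho|^2/2}\;\cH^q .
\end{equation}
For $i=0$ this follows from Le's integrality theorem \cite{Le1}, which gives $J_{L\cup K}\prod_j[\lambda_j]\in\ZZ[q^{\pm1}]$ when $L$ has zero linking matrix and the colors of $K$ lie in $\rho+Q$. For the inductive step take $\nu=0$. Then \eqref{3.7} and \eqref{3.8} involve only $[\lambda]^2\in\ZZ[q^{\pm1}]$ and integer powers of $q$. Finally $t_p(\mu)\in q^{(\sigma-p)|\rho|^2/2}\cH^q$, because $Q$ is even and $2|\rho|^2\in\ZZ$.

If $b$ is even, then $q^{|\rho|^2/2}\in\cH^q$. For odd $p$, the residue of $(|p|-1)/2$ modulo $2$ is additive under products. In both cases \eqref{3.10} gives
\begin{equation}\label{3.11}
q^{(|p_1\cdots p_n|-1)|\rho|^2/2}\,I\in\cH^q .
\end{equation}

\section{A General Rational Homology Sphere}\label{s4}

Let $L_p$ be the lens space obtained by $p$-surgery on the unknot. The following is a variant of the diagonalization lemma of Murakami and Ohtsuki \cite{Mu,Oh}.

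\begin{lemma}\label{l4.1}
Let $M$ be a RHS with $|H_1(M,\ZZ)|=b$, and let $n\ge1$. There is a connected sum $N$ of lens spaces $L_p$ such that $M\#N$ is obtained by integer surgery on an ASL, and each prime factor of $|H_1(N,\ZZ)|$ either divides $b$ or does not divide $n$. The manifold $N$ and the surgery coefficients other than $\pm1$ can be chosen to depend only on $n$ and the linking form of $M$.
\end{lemma}

A linking form is an orthogonal sum of cyclic forms $\langle c/m\rangle$ and of forms on groups $(\ZZ/2^k)^2$. Each of the latter becomes a sum of cyclic forms after adding $\langle1/2^k\rangle$ \cite{Wa,KK}. For a cyclic form $\langle c/m\rangle$, Dirichlet's theorem gives a sign $s$ and a prime $a\nmid nb$ with $a\equiv3\pmod4$ and $a\equiv sc\pmod m$. Since $-1$ is not a square modulo $a$,
\[
\langle s/am\rangle\cong\langle sa/m\rangle\oplus\langle sm/a\rangle\cong\langle c/m\rangle\oplus\langle\pm1/a\rangle .
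\]
So, after adding lens spaces $L_{\pm2^k}$ and $L_{\pm a}$, the linking form is presented by a diagonal integer matrix. Two nondegenerate symmetric integer matrices with isomorphic linking forms become congruent after adding diagonal entries $\pm1$ \cite{Du}. These operations are realized by Kirby moves. This proves the lemma.

To remove $N$ we must divide by invariants of lens spaces. By \eqref{3.4}, $t_p(\mu)$ represents $L_p$ with the meridian of the surgery curve colored by $\mu$.

\begin{lemma}\label{l4.2}
In the notation of Section \ref{s3}, the elements $t_p(\mu)$, $\mu\in\rho+Y$, generate the unit ideal of $R[x]/(x^n-1)^k$ for all $k$ and all $n$ prime to $b$.
\end{lemma}

We first find finitely many $a_\nu\in R$, indexed by $\nu\in Y$ and invariant under $W$, such that
\begin{equation}\label{4.1}
\sum_\nu a_\nu\,\eta^{2D(\nu,\lambda)}=\eta^{D(\sigma-p)|\lambda|^2}\qquad\text{for all }\lambda\in\rho+Y .
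\end{equation}
Since $\gamma(\eta)\ne0$, the right side depends only on the character $\eta^{2D(\cdot,\lambda)}$ of $Y$. There are finitely many such characters. Distinct ones define comaximal ideals of the group ring $R[Y]$, because a nonzero difference of powers of $\eta$ is a unit. So the indicator function of any $W$-orbit of characters is interpolated by an element of $R[Y]$, and also by the product of the $W$-translates of that element. A linear combination of these products solves \eqref{4.1}.

Let $j$ be congruent to $1$ modulo the order of $\eta$. Expand $\sum_\nu a_\nu q^{(j\nu,\lambda)}$ in the characters $\chi_\mu$, and let $\tau_j$ be the corresponding combination of the $t_p(\mu)$. By \eqref{3.3}, up to a unit independent of $j$,
\begin{equation}\label{4.2}
\psi\,\tau_j=\sum_{w,\nu}\sgn(w)\,a_\nu\,G_p(\rho+w\rho+\nu;\eta)\,x^{-D|\rho+w\rho+j\nu|^2/p}.
\end{equation}
Let $\mathfrak m$ be a maximal ideal of $R[x]$ containing $x^n-1$. Its residue field has some characteristic $l\nmid b$. Let $\Lambda$ be the $\mathfrak m$-adic completion of $R[x]$. It receives a map from $\cH$, and $\psi\ne0$ in $\Lambda$.

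Take $j$ divisible by $nl^i$, with $i\to\infty$. Then $x^{j/p}\to1$ in $\Lambda$. By \eqref{4.1} and \eqref{3.1}, the right side of \eqref{4.2} tends to
\[
\gamma(\eta^\sigma)\sum_w\sgn(w)\,(\eta x^{1/|p|})^{-\sigma D|\rho+w\rho|^2}.
\]
This is a unit times the value of $\psi$ at $u=\eta x^{1/|p|}$. By Lemma \ref{l3.1}(b), it is a unit times $\psi$. Let $\mathfrak a\subset\Lambda$ be the ideal generated by the $t_p(\mu)$. Ideals of $\Lambda$ are closed, so $\psi\in\psi\mathfrak a$. Since $\psi\ne0$, the ideal $\mathfrak a$ is not contained in the maximal ideal. This proves the lemma.

We now prove Theorem \ref{t1.2}. Choose $N=L_{p'_1}\#\cdots\#L_{p'_m}$ as in Lemma \ref{l4.1}. Let $p_j$ be the surgery coefficients of $M\#N$, and put $b'=|H_1(M\#N,\ZZ)|$. We work first in $\cH_{b',\eta}$. For a tuple of colors $\mu=(\mu_1,\dots,\mu_m)$ in $\rho+Y$, add the colored meridians of the lens spaces to $K$. Let $y_\mu$ be the element which Proposition \ref{p3.1} assigns to the resulting link in $M\#N$. Put
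\begin{equation}\label{4.3}
t(\mu)=\prod_it_{p'_i}(\mu_i),\qquad
\epsilon_M(\xi)=\prod_j\epsilon_{p_j}(\xi)\Big/\prod_i\epsilon_{p'_i}(\xi).
\end{equation}
Whatever the choice of $N$, the factor $\epsilon_M$ is the stated Jacobi symbol at the orders described in the theorem. Multiplicativity of $Z$ gives, for admissible $\eta\xi$,
\begin{equation}\label{4.4}
y_\mu(\xi)=t(\mu)(\xi)\;\epsilon_M(\xi)^{-1}Z(M,K;\eta\xi).
\end{equation}
By Lemma \ref{l3.1}(d), $y_\mu t(\mu')=y_{\mu'}t(\mu)$ for all $\mu,\mu'$.

In each quotient of $\cH_{b',\eta}$ by $(x^n-1)^k$, Lemma \ref{l4.2} gives a finite relation $\sum_\mu r_\mu t(\mu)=1$. Then $\sum_\mu r_\mu y_\mu$ is the unique solution $I$ of the equations $y_\mu=I\,t(\mu)$ in that quotient. By uniqueness these solutions define an element $I^N\in\cH_{b',\eta}$. It satisfies \eqref{1.6} by \eqref{4.4}, since at each $\xi$ some $t(\mu)$ is nonzero.

It remains to remove the auxiliary primes. Let $N'$ be another choice, with $b''=|H_1(M\#N',\ZZ)|$. The elements $I^N$ and $I^{N'}$ have the same values at large prime orders, so they agree in $\cH_{b'b'',\eta}$. Given $n$ prime to $b$, apply Lemma \ref{l4.1} to $n$ to get $N$, and then to $nb'$ to get $N'$. Then $n$ is prime to $b'b''$, and the common prime factors of $b'$ and $b''$ divide $b$. So the common residue of $I^N$ and $I^{N'}$ modulo $(x^n-1)^k$ has coefficients in $R[1/b']\cap R[1/b'']=R$.

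These residues define $I_\eta(M,K)\in\cH_{b,\eta}$. It satisfies \eqref{1.6} at each $\xi$ of order $n$, with $\epsilon_M(\xi)$ given by \eqref{4.3} for the manifold $N$ chosen for $n$. Uniqueness is Lemma \ref{l3.1}(d). For $\eta=1$, eq.~\eqref{3.3} gives
\begin{equation}\label{4.5}
I_1(L_p)=t_p(\rho)=q^{(3\sigma-p-2/p)|\rho|^2/2}\,
\prod_{\alpha>0}\frac{q^{(\rho,\alpha)/2|p|}-q^{-(\rho,\alpha)/2|p|}}{q^{(\rho,\alpha)/2}-q^{-(\rho,\alpha)/2}},
\end{equation}
which is a unit by Lemma \ref{l3.1}(b). By uniqueness, $I_1(M,K)=I_1(M\#N,K)/I_1(N)$ in $\cH_{b',1}$, for any sum $N$ of lens spaces $L_p$. So its expansion at $1$ is $\Ztr(M,K)$ by Proposition \ref{p3.1}. This proves Theorem \ref{t1.2}.

The first statement of Corollary \ref{c1.1} follows from Lemma \ref{l3.1}(d). Let $Y=Q$, and apply \eqref{3.11} to $M\#N$ and to $N$. The removal of auxiliary primes works equally in the variable $q$, so
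\begin{equation}\label{4.6}
q^{(b-1)|\rho|^2/2}\,I_1(M,K)\in\varprojlim_{(n,b)=1,\ k}\ZZ[1/b][q]/(q^n-1)^k .
\end{equation}
This gives \eqref{1.7}. Let $l\nmid b$ be a prime. Polynomials which converge to the element \eqref{4.6} converge to its Taylor series in $\ZZ_l[[q-1]]$. Evaluation at a root of unity of $l$-power order is continuous on that ring. So the series sums $l$-adically to the value of the element, which is given by \eqref{1.6}. This proves the corollary.

\section{Integrality for All Closed Manifolds}\label{s5}

Fix an admissible $\zeta$. All links in this section have colors in $\rho+Y$ and are evaluated at $u=\zeta$. By \eqref{3.5}, the numbers $\Omega_\pm/|\Omega_+|$ are roots of unity.

We first bound the denominators of $Z$ in terms of Heegaard genus. We then remove them by passing to cyclic branched covers. The first step uses the skein construction of quantum representations \cite{BHMV,Rob}, and lattices in the spirit of \cite{Gi2}. The second uses transfer matrices as in \cite{Gi1}. Integrality of eigenvalues plays a similar role in \cite{MW,Le2}.

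\begin{proposition}\label{p5.1}
For every $g$ there is a positive integer $N_g$ such that $N_gZ(M,K;\zeta)$ is an algebraic integer whenever $M$ has a Heegaard splitting of genus $g$ with $K$ inside one of the handlebodies.
\end{proposition}

Write $S^3=H\cup(\Sigma\times[0,1])\cup H'$, the standard splitting of genus $g$. Colored links $a\subset H$ and $a'\subset H'$ have a pairing $\langle a,a'\rangle=J_{a\cup a'}\in\ZZ[\zeta]$. It has finite rank by \eqref{2.4} with $k=1$. Let $V$ be the $\QQ(\zeta)$-span of the links in $H$, modulo the kernel of the pairing. Let $S\subset V$ be the $\ZZ[\zeta]$-span of these links. Finitely many links in $H'$ separate the points of $V$ and take integral values on $S$. So $S$ is a finitely generated lattice in $V$.

Links in $\Sigma\times[0,1]$ act on $V$ and preserve $S$. Let $\cB\subset\End(S)$ be the $\ZZ[\zeta]$-algebra which they span. We claim that $\cB$ spans $\End(V)$.

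Two compact connected oriented 3-manifolds with the same boundary differ by surgery on a link. So there is a link $L_0\subset\Sigma\times[0,1]$ on which surgery gives $H'\#H$, with $H'$ attached along $\Sigma\times0$ and $H$ along $\Sigma\times1$. This surgery turns $(S^3,a\cup a')$ into $(S^3,a)\#(S^3,a')$. Therefore $L_0$, summed over colors as in \eqref{1.3}, acts as a nonzero multiple of $a\mapsto\langle a,\emptyset\rangle\,\emptyset$. Every link in $H$ or $H'$ can be pushed into the collar. Multiplying by links on both sides thus gives all the operators $a\mapsto\langle a,a'\rangle\,a''$. This proves the claim, and so for some positive integer $N_g$
\begin{equation}\label{5.1}
N_g\End(S)\subset\cB\subset\End(S).
\end{equation}

For a nonseparating simple closed curve $c\subset\Sigma$, let $T_c^{\pm}$ be the operator of $c$ with framing $\mp1$ relative to $\Sigma$, summed over colors and divided by $\Omega_\mp$. Surgery on this curve gives the mapping cylinder of a Dehn twist. Invariance of $Z$ therefore shows that $T_c^+T_c^-=1$, and that conjugation by $T_c^\pm$ acts on links in the collar by this twist. So the group $\Gamma$ generated by these operators normalizes $\cB$.

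If $c$ bounds a disc in $H$, then $T_c^\pm$ twists the links in $H$ along that disc. It preserves $S$, so its determinant is a unit. Dehn twists along nonseparating curves generate the mapping class group, which is transitive on such curves. Hence all the $T_c^+$ are conjugate in $\Gamma$, and every element of $\Gamma$ has unit determinant.

Let $T\in\Gamma$, and localize at a prime of $\ZZ[\zeta]$ with valuation $v$. Let $m_i$ be the valuations of the elementary divisors of $T$ relative to $S$. By \eqref{5.1}, $T\End(S)T^{-1}\subset N_g^{-1}\End(S)$, so $m_i-m_j\ge-v(N_g)$ for all $i,j$. Since $\sum m_j=0$, some $m_j$ is nonnegative, and so every $m_i\ge-v(N_g)$. Thus $N_gT$ preserves $S$.

Finally, let $(M,K)$ have a splitting as in the statement, with $K\subset H$. Write its gluing map as the standard one times a product of Dehn twists. This gives a surgery presentation which shows that $Z(M,K;\zeta)$ is a root of unity times $\langle TK,\emptyset\rangle$ for some $T\in\Gamma$. This proves the proposition.

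We now prove Theorem \ref{t1.3}. The manifold $M$ has an open book decomposition with connected binding $B$ \cite{My}. By Alexander's theorem for open books \cite{Sk,Pa}, we may assume that $K$ is a closed braid, meeting each page $\Pi$ transversally in $k$ points. Let $(M_n,K_n)$ be the $n$-fold cyclic cover of $(M,K)$, branched along $B$, which is defined by the fibration.

Two pages cut $M_n$ into two copies of $\Pi\times[0,1]$, each containing $k$ vertical arcs of $K_n$. Transfer neighborhoods of the arcs in the second copy to the first copy. We get a Heegaard splitting of genus $g=2\,{\rm genus}(\Pi)+k$ with $K_n$ inside one handlebody. By Proposition \ref{p5.1},
\begin{equation}\label{5.2}
N_g\,Z(M_n,K_n;\zeta)\ \text{ is an algebraic integer for all }n\ge1 .
\end{equation}

Next we find periodic surgery presentations of these covers. Choose a framed link in $M\setminus(B\cup K)$ on which surgery gives $S^3$. By pushing it across $B$, arrange that each component has intersection number zero with $\Pi$. The dual surgery curves in $S^3$ then have linking number zero with $B$. Unknot $B$ by crossing changes, each made by a $\pm1$-surgery on a circle having linking number zero with $B$.

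We obtain a surgery link $L$ for $M$, with $m$ components say, in the complement of the unknot $B$. Each component has linking number zero with $B$, and the linking number with $B$ defines the same cyclic covers as the fibration. Cut $L\cup K$ along a disc spanning $B$ to get a tangle $T$. Then the closure of $T^n$ is a surgery presentation of $(M_n,K_n)$. It has $nm$ surgery components, each projecting homeomorphically onto a component of $L$.

Mark a point on each component of $L$. Consider all colorings of the endpoints of $T$ on one side, with colors from $\cA$ on $L$ and the given colors on $K$. Let $X$ be the direct sum of the corresponding tensor products of modules at $u=\zeta$. Let $A\in\End(X)$ be the sum of the operators of $T$ over all colorings by $\cA$ of its strands belonging to $L$. Each term is weighted by $[\lambda]/|\Omega_+|$ for each marked point of color $\lambda$.

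Let $\kappa$ be the pivotal element acting on $X$. It commutes with $A$, and its eigenvalues are roots of unity. Up to a root of unity, $Z(M_n,K_n;\zeta)$ equals
\begin{equation}\label{5.3}
\Tr(\kappa A^n)=\sum_yc_y\,y^n .
\end{equation}
Here $y$ runs over the distinct nonzero eigenvalues of $A$, and $c_y$ is the trace of $\kappa$ on the generalized eigenspace of $y$. Each $c_y$ is a sum of roots of unity, so it is an algebraic integer.

By Vandermonde's determinant, $c_yy^n$ is a linear combination of finitely many consecutive terms of the sequence \eqref{5.3}, with algebraic coefficients independent of $n$. By \eqref{5.2}, the denominators of $c_yy^n$ are bounded as $n\to\infty$. So $y$ is an algebraic integer whenever $c_y\ne0$. Taking $n=1$ in \eqref{5.3} proves Theorem \ref{t1.3}.

\section{Discussion}\label{s6}

For $sl_2$ and prime $r$, reducing Corollary \ref{c1.1} modulo $r$ gives Theorem \ref{t1.1}. For any $\fg$, the congruences at large primes characterize the perturbative series of Ohtsuki and Le \cite{Oh,Le2}, so $\Ztr(M)$ is that series up to normalization. Kuriya, Le and Ohtsuki \cite{KLO} recovered it from the Le--Murakami--Ohtsuki invariant. Hence that invariant and the linking form determine Witten's invariants of a RHS for all $\fg$ at all admissible roots of order prime to $b$. For $b=1$, eq.~\eqref{4.6} gives a new construction of the invariant of \cite{HL} and extends it to colored links.

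The primes dividing $b$ must be inverted in Theorem \ref{t1.2}. By \eqref{4.5}, the series $\Ztr(L_p)$ already has constant term $|p|^{-N_+}$. Theorem \ref{t1.3} shows that these denominators nevertheless disappear at every admissible root. The expansions of $I_\eta$ at $x=1$, for $\eta\ne1$, are the higher rank analogs of the new Ohtsuki series of \cite{BBL}. By Lemma \ref{l3.1}(d), each of them determines the invariants at all admissible roots $\eta\xi$, once the linking form is known. We have not established any relation between the series for different $\eta$ of different orders.

Throughout, the trivial connection contribution has meant the surgery integral \eqref{1.4}. Quantum field theory predicts that this series also appears in the asymptotic expansion of $Z(M;\zeta)$ as $q=e^{2\pi i/r}$ tends to $1$ in the complex plane. That prediction is part of Witten's asymptotic expansion conjecture. Our results are arithmetic, and they neither use nor prove it.

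\end{document}
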